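\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Normal Subgroups of Holomorphic Gauge Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32Q56; 20H05; 20G35; 32L05; 19B37; 15A23}

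\begin{abstract}
We determine the normal subgroups of the group of holomorphic sections of a bundle of simple complex Lie groups over a finite dimensional Stein space. Each of them lies between two subgroups attached to a unique ideal of holomorphic functions, and the gap between the two is topological. No isotropy is assumed: the result covers special automorphisms of vector bundles of every rank $k\geq 2$, and also bundles with no nontrivial unipotent sections. It is deduced from a bounded factorization into conjugates of prescribed sections, which includes holomorphic factorization into unipotents, exponentials and commutators.
\end{abstract}

\maketitle

\section{Introduction}

The conjugates of any non-scalar matrix in $\SL_k(\C)$ generate the whole group. Over a commutative ring $R$, each ideal gives rise to new normal subgroups of $\SL_k(R)$, and the congruence subgroup problem asks whether these are essentially all. The problem has two halves. The first is to place every normal subgroup between the elementary subgroup and the full congruence subgroup of some ideal. Following Bass \cite{Bas64}, this was done for $k\geq 3$ by Wilson \cite{Wil72} and Golubchik \cite{Gol73}. Stavrova and Stepanov \cite{SS18} extended it to reductive groups of isotropic rank at least two. The second half is to compute the gap between the two subgroups, as Bass, Milnor and Serre \cite{BMS67} did for rings of integers. All of this rests on calculations with unipotent elements. In rank one the first half holds for special rings \cite{Vas90} but fails in general, and in an anisotropic group there are no unipotent elements to calculate with.

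For rings of functions, the second half at the unit ideal is the Vaserstein problem. Thurston and Vaserstein \cite{TV86,Vas88} factored nullhomotopic continuous maps to $\SL_k(\C)$ into elementary matrices. Ivarsson and Kutzschebauch \cite{IK12} did the same for holomorphic maps on Stein spaces, answering a question of Gromov \cite{Gro89}, and Schott \cite{Sch25} treated the symplectic group. Hultgren and Wold \cite{HW19} passed from matrices to continuous automorphisms of vector bundles and posed the holomorphic problem, which Ioni\c t\u a and Kutzschebauch \cite{IoK23} solved in rank two. See \cite{HK25} for a survey.

These factorization theorems say that one particular normal subgroup is as large as topology permits. In this paper we describe all normal subgroups, for all simple groups and all twists of them.

Let $X$ be a finite dimensional reduced Stein space and let $G$ be a connected complex Lie group whose Lie algebra $\fg$ is simple. Let $\cG\to X$ be a locally trivial holomorphic bundle of groups with fiber $G$, and let $\cL$ be its bundle of Lie algebras. The basic example is the bundle $\SL(V)$ of automorphisms of determinant one of a holomorphic vector bundle $V$. Others are the symplectic and simple orthogonal groups of bundles with a form, and the elements of norm one in a bundle of matrix algebras. We write $\Gamma$ for the group of holomorphic sections of $\cG$. We write $\Gamma_0$ for the subgroup of \emph{nullhomotopic} ones, that is, those joined to $1$ by a homotopy of continuous sections.

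The \emph{level} $\ell(h)$ of $h\in\Gamma$ is the ideal of $\cO(X)$ generated by the functions $\lambda((\Ad h-1)\eta)$, where $\eta$ and $\lambda$ are holomorphic sections of $\cL$ and $\cL^*$. It is finitely generated, and its zero set is the set where $h$ is central. For a finitely generated ideal $I$ with zero set $X_0$ put
\begin{align*}
C(I)&=\{g\in\Gamma:\ell(g)\subset I\},\\
\Gamma(I)&=\{g\in C(I): g=1\text{ on }X_0\},\\
\Gamma_0(I)&=\{g\in\Gamma(I): g\text{ is nullhomotopic relative to }X_0\}.
\end{align*}
In the last line the homotopy consists of continuous sections equal to $1$ on $X_0$. For an arbitrary ideal we define these groups as unions over its finitely generated subideals. All three are normal in $\Gamma$. The group $\Gamma(I)$ is the principal congruence subgroup, and $\Gamma_0(\cO(X))=\Gamma_0$. Our main result is the following.

\begin{theorem}\label{thm:normal}
A subgroup $H\subset\Gamma$ is normalized by $\Gamma_0$ if and only if there is an ideal $I\subset\cO(X)$ such that
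$$\Gamma_0(I)\subset H\subset C(I).$$
The ideal is unique, and it equals $\sum_{h\in H}\ell(h)$.
\end{theorem}

No closedness is assumed of $H$ or of $I$. The theorem applies in particular to all normal subgroups of $\Gamma$ and of $\Gamma_0$. It follows from a factorization theorem with a uniform bound.

\begin{theorem}\label{thm:conj}
For every $G$, $d$ and $m$ there is a number $N=N(G,d,m)$ with the following property. Let $\dim X\leq d$, let $h_1,\ldots,h_m\in\Gamma$ and put $I=\ell(h_1)+\cdots+\ell(h_m)$. Then every $g\in\Gamma_0(I)$ is a product of at most $N$ factors of the form
$$a\,h_j^{\pm1}a^{-1},\qquad a\in\Gamma_0.$$
\end{theorem}

The gap left in Theorem~\ref{thm:normal} is computed by the Oka--Grauert principle.

\begin{theorem}\label{thm:kernel}
Let $I$ be a finitely generated ideal with zero set $X_0$. Then $\Gamma(I)/\Gamma_0(I)$ is isomorphic to the group of homotopy classes, relative to $X_0$, of continuous sections of $\cG$ that equal $1$ on $X_0$. Moreover, restriction embeds $C(I)/\Gamma(I)$ in the group of continuous sections over $X_0$ of the center of $\cG$.
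\end{theorem}

\begin{remark}
The polynomial analog of Theorem~\ref{thm:normal} is false already for $\SL_2$. Nagao's decomposition of $\SL_2(\C[z])$ as an amalgam \cite{Nag59} shows that the normal closure of the elementary matrix $e_{12}(z)$ does not contain $e_{12}(z^2)$. In $\SL_2(\cO(\C))$ it does.
\end{remark}

\begin{remark}
Our proof gives no explicit value for $N(G,d,m)$.
\end{remark}

\subsection{The congruence subgroup problem}
In low dimensions the topology disappears, and the congruence subgroup property holds in its strict form.

\begin{corollary}\label{cor:csp}
Let $X$ be a connected Stein manifold of dimension at most two and let $G$ be simply connected. Then every normal subgroup of $\Gamma$ lies between $\Gamma(I)$ and $C(I)$ for a unique ideal $I$. In contrast, for the trivial bundle over $\C^3$ and $I=(z_1^2+z_2^2+z_3^2-1)$ we have $\Gamma(I)/\Gamma_0(I)\cong\mathbb Z$.
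\end{corollary}

For a ring $R$ let $\SL_k(R,I)$ be the kernel of reduction modulo $I$. Let $E_k(R,I)$ be the normal closure, in the elementary group $E_k(R)$, of the elementary matrices congruent to the identity modulo $I$. The next statement is a counterpart for Stein algebras of the computation in \cite{BMS67}. For the unit ideal it is the theorem of \cite{IK12}.

\begin{corollary}\label{cor:bms}
Let $R=\cO(X)$, let $k\geq2$, and let $I$ be a finitely generated ideal with zero set $X_0$. Then $\SL_k(R,I)/E_k(R,I)$ is the group of homotopy classes of maps of pairs $(X,X_0)\to(\SL_k(\C),1)$.
\end{corollary}

\subsection{Unipotent factorization}
A section is \emph{unipotent} if all its values are. Applying the theorems to such sections gives the following. Part (2) is the statement asked for in \cite{HW19}, and its first assertion for $k=2$ refines the theorem of \cite{IoK23}.

\begin{corollary}\label{cor:unip}
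\begin{enumerate}
\item The unipotent holomorphic sections of $\cG$ generate $\Gamma_0(I_u)$, where $I_u$ is the sum of their levels.
\item Every nullhomotopic special holomorphic automorphism of a vector bundle of rank $k\geq2$ over $X$ is a product of holomorphic automorphisms $E_j$ with $(E_j-1)^2=0$ and $\operatorname{rank}(E_j-1)\leq1$. The number of factors is bounded in terms of $k$ and $\dim X$.
\end{enumerate}
\end{corollary}

\begin{remark}\label{rem:aniso}
The anisotropic case $I_u=0$ does occur, for the usual reason that a conic bundle need not have a meromorphic section. Let $X=\SL_3(\C)/\mathrm{SO}_3(\C)$ be the manifold of ternary quadratic forms $q$ of determinant one, and let $\cG_q=\mathrm{SO}(q)$. A unipotent section $u\neq1$ fixes exactly one isotropic line wherever $u(q)\neq 1$. The closure of this family of lines is a divisor of fiber degree one in the conic bundle $\SL_3(\C)/B\to X$, where $B$ is a Borel subgroup of $\mathrm{SO}_3(\C)$. But $H^2(\SL_3(\C)/B,\mathbb Z)$ is the character group of $B$, whose generator has fiber degree $\pm2$. So no such $u$ exists.
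\end{remark}

\subsection{Commutators, words and exponentials}
The following factorizations hold whether or not unipotent sections exist.

\begin{corollary}\label{cor:words}
Let $N=N(G,d,d+1)$, where $d=\dim X$, and let $w$ be a nontrivial element of a free group. Every $g\in\Gamma_0$ is a product of at most $N$ values of $w^{\pm1}$ on $\Gamma_0$. It is also a product of at most $N$ exponentials of holomorphic sections of $\cL$. In particular, $\Gamma_0$ is uniformly perfect and has no proper subgroup of finite index.
\end{corollary}

For instance, a nullhomotopic element of reduced norm one in a holomorphic Azumaya algebra over $X$ is a product of boundedly many commutators. This is an Oka principle for the Tannaka--Artin problem. Exponential factorization was previously derived from unipotent factorization \cite{DK19,IoK23}, a route which is closed in the situation of Remark~\ref{rem:aniso}.

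\subsection{Overview of proofs}
We regard
$$a_1k_1a_1^{-1}\cdots a_Nk_Na_N^{-1}=g,\qquad k_i\in\{h_1^{\pm1},\ldots,h_m^{\pm1}\},$$
as an equation for the sections $a_i$. As in \cite{IK12}, we first solve it continuously and then apply an Oka principle. There are three difficulties.

The first is to find sprays on the solution spaces, since the root subgroups used in earlier work are not available. The solution spaces parametrize representations of the fundamental group of a punctured sphere, and we use Goldman's twist flows \cite{Gol86}. We prove that, for every $G$, the twists associated with the single class function $\tr\Ad$ span the tangent space on an explicit open set (Proposition~\ref{prop:twist}). For $\SL_2$, the corresponding spanning property on character varieties goes back to Goldman and Xia \cite{GX11}, and twist flows were used as sprays there by An, Du, Guo, Wang and Xie \cite{ADGWX26}.

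The second is that the equation degenerates along the zero set $X_0$ of $I$, where an exact holomorphic solution must be supplied in advance. To first order this amounts to writing an arbitrary endomorphism of $\cL$ as a sum of operators $\pm\Ad a$. We achieve this with a second Oka principle and the Capelli polynomial (Proposition~\ref{prop:sums}). An implicit function argument in the style of Tougeron then gives an exact solution near $X_0$. This step is what produces the ideal $I$ itself rather than a power of it.

The third is to keep the number of factors finite on the noncompact set $X\setminus X_0$. Here we use uniform homotopies, as in \cite{Vas88} and \cite{HW19}.

\subsection{Organisation of the paper}
Section~\ref{sec:twist} proves an Oka principle for products of conjugates, Theorem~\ref{thm:oka}. Section~\ref{sec:sums} proves Proposition~\ref{prop:sums}. Theorems~\ref{thm:normal}--\ref{thm:kernel} are proved in Section~\ref{sec:proofs}, which ends with the proofs of the corollaries.

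\section{Twist flows and the Oka principle}\label{sec:twist}

\subsection{Conventions and generic choices}
Complex spaces are reduced, second countable and finite dimensional. We put $n=\dim G$, $\chi=\tr\circ\Ad$ and $[a,h]=aha^{-1}h^{-1}$, and we let $\kappa$ be the Killing form. Vector bundles are identified with their sheaves of sections.

We use the following standard facts about Stein spaces (see \cite{For17}). A surjection of coherent sheaves is surjective on global sections. In particular, a function belongs to a finitely generated ideal as soon as all its germs do. Every vector bundle is a direct summand of a trivial one, and every closed subvariety is the zero set of finitely many functions. A closed Stein subvariety of a complex space has a basis of Stein neighbourhoods \cite{Siu76}. The total space $\cG$ is Stein, because $\Ad:\cG\to\End\cL$ is a finite map.

\begin{lemma}\label{lem:generic}
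Let $Y$ be a complex space of dimension at most $d$, and let $\Sigma\subset Y\times\C^p$ be a closed subvariety containing no set $\{y\}\times\C^p$. Then there are $t_0,\ldots,t_d\in\C^p$ such that each $y\in Y$ satisfies $(y,t_i)\notin\Sigma$ for some $i$.
\end{lemma}
\begin{proof}
Pick a point $y_\nu$ in each irreducible component of $Y$. By Baire's theorem there is $t_0$ with $(y_\nu,t_0)\notin\Sigma$ for all $\nu$. The subvariety $\{y:(y,t_0)\in\Sigma\}$ has dimension less than $d$, and we conclude by induction.
\end{proof}

Fix holomorphic sections $\eta_1,\ldots,\eta_r$ spanning every fiber of $\cL$, and put
\begin{equation}\label{eq:family}
a(t)=\exp(t_1\eta_1)\cdots\exp(t_r\eta_r)\in\Gamma_0,\qquad t\in\C^r.
\end{equation}
For each $x$ the values $a(t)(x)$ fill a neighbourhood of $1$ in $\cG_x$, so they are Zariski dense. We apply Lemma~\ref{lem:generic} to tuples of such sections. For example, $\Ad G$ spans $\End\fg$ by Burnside's theorem, so there are
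\begin{equation}\label{eq:b}
b_1,\ldots,b_s\in\Gamma_0\ \text{ such that the }\Ad b_i(x)\text{ span }\End\cL_x\text{ for all }x\in X.
\end{equation}

\subsection{Sprays}
A \emph{spray} for a holomorphic submersion $\pi:Z\to Y$ of manifolds is a holomorphic map $\sigma:Z\times\C^j\to Z$ such that $\sigma(z,0)=z$, $\pi(\sigma(z,t))=\pi(z)$, and $\partial_t\sigma(z,0)$ has image $\ker d\pi_z$. Sprays pull back under holomorphic maps into $Y$. We need Forstneri\v c's extension of Gromov's Oka principle to ramified maps, in the following special case.

\begin{theorem}[{\cite[Theorem 2.1]{For03}}]\label{thm:forstneric}
Let $\pi:Z\to X$ be a holomorphic map from a complex space onto a Stein manifold, and let $X_0\subset X$ be a closed subvariety. Assume that every point of $X\setminus X_0$ has a neighbourhood $O$ such that $\pi^{-1}(O)\to O$ is a submersion of manifolds with a spray. Then every continuous section of $\pi$ which is holomorphic near $X_0$ is homotopic, through continuous sections, to a holomorphic one.
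\end{theorem}

The next lemma is a form of a familiar device from Anders\'en--Lempert theory \cite{KK11}.

\begin{lemma}\label{lem:spray}
Let $\pi:P\to Q$ be a morphism of smooth affine varieties. Let $V_1,\ldots,V_L$ be algebraic vector fields on $P$ which are $\C$-complete and annihilated by $d\pi$. Assume that outside a closed subvariety $B\subset P$ the map $\pi$ is a submersion and the $V_i$ span $\ker d\pi$. Let $\Sigma$ be the set of points whose orbit under the group generated by the flows lies in $B$. Then $\Sigma$ is a closed subvariety, and $\pi:P\setminus\Sigma\to Q$ is a submersion with a spray.
\end{lemma}
\begin{proof}
Let $\mathfrak a\subset\C[P]$ be the ideal generated by all $V_{i_1}\cdots V_{i_k}\varphi$, where $k\geq0$ and $\varphi$ vanishes on $B$. Since $\C[P]$ is Noetherian, it is generated by those with $k\leq k_0$ for some $k_0$. The ideal is stable under the $V_i$, so its zero set is invariant under the flows and hence lies in $\Sigma$.

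For $t\in\C^{k_0L}$ let $\Phi_t$ be the composition of the flows of the list $V_1,\ldots,V_L$ repeated $k_0$ times. If $\Phi_t(z)\in B$ for all $t$, then differentiation at $t=0$ shows that $\mathfrak a$ vanishes at $z$. Thus $\Sigma$ is the zero set of $\mathfrak a$, and every $z\notin\Sigma$ is moved off $B$ by some $\Phi_t$. By Lemma~\ref{lem:generic}, finitely many values of $t$ suffice for all $z\notin\Sigma$.

Since $\pi\circ\Phi_t=\pi$, the map $\pi$ is a submersion on $P\setminus\Sigma$, and the finitely many fields $\Phi_t^*V_i$ span $\ker d\pi$ there. These fields are complete and their flows preserve $P\setminus\Sigma$. The composition of their flows is a spray.
\end{proof}

\subsection{Twist flows}
For $c=(c_1,\ldots,c_N)\in G^N$ and $J\subset\{1,\ldots,N\}$, let $c_J$ be the product of the $c_i$, $i\in J$, in increasing order.

\begin{definition}
An interval $A\subset\{1,\ldots,N\}$ is \emph{spanning} for $c$ if the operators $\Ad c_J$, $J\subset A$, span $\End\fg$. The tuple $c$ is \emph{rich} if it has three disjoint spanning intervals.
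\end{definition}

Richness is a Zariski open condition. It is invariant under $\Aut G$, and it persists when further entries are appended.

\begin{lemma}\label{lem:rigid}
Let $c$ be rich, let $u\in\fg^N$ and put $c_i(\epsilon)=\exp(\epsilon u_i)c_i$. If the derivative of $\chi(c(\epsilon)_J)$ at $\epsilon=0$ vanishes for every $J$, then there is $\theta\in\fg$ with $u_i=(1-\Ad c_i)\theta$ for all $i$.
\end{lemma}
\begin{proof}
Write $\rho_J=\Ad c_J$, and let $\rho_J'$ be the derivative of $\Ad c(\epsilon)_J$ at $0$. Let $A_1<A_2<A_3$ be spanning intervals. For $J\subset A_\mu$ and $K\subset A_\nu$ with $\mu\neq\nu$, the hypothesis for $J\cup K$ reads
$$\tr(\rho_J'\rho_K)+\tr(\rho_J\rho_K')=0.$$
The $\rho_K$ span $\End\fg$, so every linear relation among the $\rho_J$, $J\subset A_\mu$, also holds among the $\rho'_J$. Hence there are linear maps $D_\mu:\End\fg\to\End\fg$ with $D_\mu\rho_J=\rho'_J$ for $J\subset A_\mu$. For $\mu\neq\nu$, the map $D_\mu$ is minus the adjoint of $D_\nu$ with respect to the trace form. As there are three intervals, the $D_\mu$ all equal one skew map $D$.

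Taking one subset from each interval we get
$$\tr(D(x)yz)+\tr(xD(y)z)+\tr(xyD(z))=0,\qquad x,y,z\in\End\fg.$$
The last term equals $-\tr(D(xy)z)$. So $D$ is a derivation of a matrix algebra, and $D(x)=\Theta x-x\Theta$ for some $\Theta\in\End\fg$.

Given $i$, choose $\nu$ with $i\notin A_\nu$. The hypothesis for the sets $\{i\}\cup K$, $K\subset A_\nu$, gives $\rho'_{\{i\}}=D\rho_{\{i\}}$. This says that
$$\ad u_i=\Theta-(\Ad c_i)\Theta(\Ad c_i)^{-1}.$$
The orthogonal projection of $\End\fg$ onto $\ad\fg$ commutes with conjugation by $\Ad G$. Let $\ad\theta$ be the projection of $\Theta$.
\end{proof}

Consider the morphism
$$\pi:G^N\times G^N\to G^N\times G,\qquad \pi(k,a)=(k,c_1\cdots c_N),\qquad c_i=a_ik_ia_i^{-1}.$$
Define $F:G\to\fg$ by $\kappa(F(c),v)=\tr(\ad v\circ\Ad c)$. The right side is the derivative of $\chi(\exp(\epsilon v)c)$ at $0$. The map $F$ is equivariant under $\Aut G$, so $\exp(tF(c))$ commutes with $c$.

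Fix $J$, and put $q_l=c_{J\cap\{1,\ldots,l-1\}}$, $\zeta=F(c_J)$ and $z=\exp(t\zeta)$. The \emph{twist flow} of $J$ fixes $k$ and is given by
\begin{equation}\label{eq:twist}
a_i\mapsto za_i\quad(i\in J),\qquad a_l\mapsto zq_l^{-1}z^{-1}q_l\,a_l\quad(l\notin J).
\end{equation}
It leaves $c_J$ unchanged, and also $q_la_l$ for $l\notin J$. Using the $a_i$, $i\in J$, and the $q_la_l$, $l\notin J$, as coordinates, we see that it is a one-parameter group defined for all $t\in\C$. It preserves $\pi$, because
$$c_1\cdots c_N=\Big(\prod_{l\notin J}(q_la_l)k_l(q_la_l)^{-1}\Big)\,c_J.$$
Its generator $V_J$ is an algebraic vector field, invariant under $\Aut G$.

\begin{proposition}\label{prop:twist}
At every point $(k,a)$ for which $c$ is rich, $\pi$ is a submersion and the fields $V_J$ span $\ker d\pi$.
\end{proposition}
\begin{proof}
Identify $\xi\in\fg^N$ with the tangent vector of the curve $(k,(\exp(\epsilon\xi_i)a_i)_i)$. The right logarithmic derivative of $c_1\cdots c_N$ along it is
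$$\sum_i\Ad(c_1\cdots c_{i-1})(1-\Ad c_i)\xi_i.$$
A vector orthogonal to all these is fixed by $\Ad c_1$, then by $\Ad c_2$, and so on. It is therefore fixed by all $\Ad c_J$. These span $\End\fg$, so the vector is zero. Thus $\pi$ is a submersion and $\ker d\pi$ has dimension $Nn-n$.

By \eqref{eq:twist}, $V_J$ has components $\xi_i=\zeta$ for $i\in J$ and $\xi_l=\zeta-\Ad(q_l^{-1})\zeta$ for $l\notin J$. Define $y^J\in\fg^N$ by $y_i^J=\Ad(q_i^{-1})\zeta$ for $i\in J$ and $y^J_l=0$ for $l\notin J$. Telescoping gives
$$\Ad(q_l^{-1})\zeta=\zeta-\sum_{i<l}(1-\Ad c_i^{-1})y_i^J,$$
and hence, for every $l$,
$$\xi_l=y_l^J+\sum_{i<l}(1-\Ad c_i^{-1})y^J_i.$$
So $V_J$ is the image of $y^J$ under an invertible linear map which does not depend on $J$. For $u\in\fg^N$ we have
$$\sum_i\kappa(y^J_i,u_i)=\kappa\Big(F(c_J),\sum_{i\in J}\Ad(q_i)u_i\Big)=\frac{d}{d\epsilon}\Big|_{0}\chi(c(\epsilon)_J).$$
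By Lemma~\ref{lem:rigid}, the common annihilator of the $y^J$ has dimension at most $n$. The $V_J$ therefore span a subspace of $\ker d\pi$ of dimension at least $Nn-n$.
\end{proof}

\subsection{The Oka principle for products of conjugates}

\begin{theorem}\label{thm:oka}
Let $X$ be a Stein manifold, $X_0$ a closed subvariety and $k_1,\ldots,k_N,g\in\Gamma$. Let $a_1,\ldots,a_N$ be continuous sections of $\cG$, holomorphic near $X_0$, such that
\begin{equation}\label{eq:main}
a_1k_1a_1^{-1}\cdots a_Nk_Na_N^{-1}=g.
\end{equation}
Assume that for some $M\leq N$ the sections $a_1,\ldots,a_M$ are holomorphic on $X$, and that $(a_ik_ia_i^{-1})_{i\leq M}$ is rich at every point of $X\setminus X_0$. Then $(a_1,\ldots,a_N)$ is homotopic to a holomorphic solution of \eqref{eq:main}.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:spray} to $\pi$ and the fields $V_J$, with $B$ the set where $c$ is not rich. The resulting subvariety $\Sigma$ is invariant under $\Aut G$. Hence the condition $(k(x),z)\in\Sigma$, for $z\in\cG_x^N$, is independent of the trivialization. It defines a closed subvariety $\Sigma_X$ of the fiber power $\cG^N$.

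Let $Z\subset\cG^N$ be the subvariety defined by \eqref{eq:main}, and let $Z^\circ=Z\setminus\Sigma_X$. Over a trivializing open set, $Z^\circ$ is the pullback by $(k,g)$ of the submersion given by Lemma~\ref{lem:spray}. So $Z^\circ\to X$ is a submersion with sprays locally over $X$.

The given section may meet $\Sigma_X$ over $X_0$, so we must remove $\Sigma_X$ over $X\setminus X_0$ only. We do this by a variant of Jouanolou's trick. Choose $\varphi_1,\ldots,\varphi_p\in\cO(\cG^N)$, depending only on the first $M$ components, whose common zero set is the set where the first $M$ conjugates do not form a rich tuple. This set contains $\Sigma_X$. Add functions so that the zero set of $\varphi=(\varphi_1,\ldots,\varphi_p,\ldots,\varphi_q)$ is exactly $\Sigma_X$. For $l\leq p$ the functions $\psi_l=\varphi_l(a_1,\ldots,a_N)$ are holomorphic on $X$, and they have no common zero outside $X_0$. Let
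$$Z'=\{(z,y_1,\ldots,y_p)\in Z\times(\C^q)^p:\ y_l\cdot\varphi(z)=\psi_l(x)\text{ for all }l\},$$
where $x$ is the base point of $z$. The given solution lifts to a continuous section of $Z'\to X$, holomorphic near $X_0$, by taking for $y_l$ the $l$-th standard basis vector.

Over $X\setminus X_0$ the equations force $\varphi(z)\neq0$. There $Z'$ is a bundle of affine spaces over $Z^\circ$, and so it is a submersion of manifolds over $X\setminus X_0$. Let $O\subset X\setminus X_0$ be a Stein open set over which $Z^\circ$ has a spray $\sigma:Z^\circ|_O\times\C^j\to Z^\circ|_O$. The manifold $Z'|_O\times\C^j$ is Stein, and $\varphi(\sigma(z,t))$ has no zeros on it. So there is a holomorphic map $\beta=\beta(z,y,t)$ into $\C^q$ with $\beta\cdot\varphi(\sigma(z,t))=1$. For $v\in(\C^q)^p$ set
$$y_l'=y_l+v_l+\big(\psi_l(x)-(y_l+v_l)\cdot\varphi(\sigma(z,t))\big)\,\beta.$$
Then $(z,y;t,v)\mapsto(\sigma(z,t),y')$ takes values in $Z'|_O$, preserves the fibers over $O$, and is the identity at $(t,v)=0$. Its $v$-derivatives span the tangent spaces of the affine fibers. Its $t$-derivatives project onto the vertical tangent spaces of $Z^\circ$. It is therefore a spray, and Theorem~\ref{thm:forstneric} applies to $Z'$. Projecting to $Z$ completes the proof.
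\end{proof}

\section{Sums of adjoint operators}\label{sec:sums}

In this section $X$ is a Stein manifold. We prove the following linearized form of the main theorem.

\begin{proposition}\label{prop:sums}
Every holomorphic endomorphism of the vector bundle $\cL$ is a finite sum of operators $\pm\Ad a$ with $a\in\Gamma_0$.
\end{proposition}

By Ostrand's theorem \cite{Ost71}, every open cover of $X$ has a locally finite refinement by relatively compact open sets, divided into finitely many \emph{colours} so that sets of the same colour are disjoint. We call this a coloured cover. Sections of $\cG$ that equal $1$ outside compact subsets of the members of one colour combine into a single section.

\begin{lemma}\label{lem:trace}
Every $f\in\cO(X)$ is a finite sum of functions $\pm\chi(a)$ with $a\in\Gamma_0$.
\end{lemma}
\begin{proof}
\emph{Sprays.} For $N\geq2$ and given signs, consider $\Phi(a)=\sum_i\pm\chi(a_i)$ on $G^N$. We claim that $\Phi$ has a spray on the complement of its critical set.

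The conjugates of a long root vector span $\fg$, and each such conjugate $e$ satisfies $(\ad e)^3=0$. Take a basis of $\fg$ consisting of them. Let $\partial_\alpha$ run through the corresponding left invariant fields on the $N$ factors. For $\alpha,\beta$ belonging to different factors put
$$V_{\alpha\beta}=(\partial_\beta\Phi)\,\partial_\alpha-(\partial_\alpha\Phi)\,\partial_\beta.$$
The commuting fields $\partial_\alpha,\partial_\beta$ generate an action of $\C^2$, and along its orbits $\Phi$ is a polynomial of degree at most two. So $V_{\alpha\beta}$ is affine linear on each orbit, and hence complete. It annihilates $\Phi$.

Let $B$ be the set where at most one $a_i$ is a regular point of $\chi$. At a point outside $B$ there are $\beta,\gamma$ in different factors with $\partial_\beta\Phi\neq0\neq\partial_\gamma\Phi$. The fields $V_{\alpha\beta}$, with $\alpha$ outside the factor of $\beta$, and $V_{\alpha\gamma}$, with $\alpha\neq\beta$ in the factor of $\beta$, form a basis of $\ker d\Phi$. So Lemma~\ref{lem:spray} applies, and it remains to identify $\Sigma$.

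Critical points of $\Phi$ are fixed by all the flows, so they lie in $\Sigma$. Suppose instead that $\partial_\gamma\Phi\neq0$ at a point. Then short flows of the fields $V_{\alpha\gamma}$ move any factor other than that of $\gamma$ through an open set. Since $\chi$ is not constant, the orbit leaves $B$. Thus $\Sigma$ is the critical set, and the claim follows.

\emph{A continuous solution.} Let $\iota:\SL_2(\C)\to G$ belong to a long root. Under $\iota$, the algebra $\fg$ is the sum of one adjoint representation, $\mu\geq0$ standard ones and some trivial ones. Put $p(x,y)=\iota(e_{12}(x)e_{21}(y))$. The matrix in the argument has trace $2+xy$, so
$$\chi(p(x,y))-\chi(p(x,-y))=(8+2\mu)\,xy.$$
Take a coloured cover $\{O_\nu\}$ by trivializing sets and a subordinate partition of unity $\{\rho_\nu\}$. Take also functions $\psi_\nu$ with compact support in $O_\nu$ which equal $1$ on the support of $\rho_\nu$. Substitute $x=\psi_\nu$ and $y=\rho_\nu f/(8+2\mu)$, and combine the sections of each colour. This gives $f=\sum_i\pm\chi(a_i)$ with finitely many nullhomotopic continuous sections $a_i$.

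By Lemma~\ref{lem:generic} there are finitely many $b\in\Gamma_0$ such that at each point one of them is a regular point of $\chi$. Adding the terms $\chi(b)-\chi(b)$, we obtain a continuous section of
$$Z=\{z\in\cG^N:\ \Phi(z)=f(x),\ z\text{ is a regular point of }\Phi|_{\cG_x^N}\}.$$
By the first part, $Z\to X$ is a submersion with sprays locally over $X$. Theorem~\ref{thm:forstneric} with $X_0=\emptyset$ deforms the section to a holomorphic one, whose components lie in $\Gamma_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sums}]
The sums in question form a ring $S$, and $\tr S=\cO(X)$ by Lemma~\ref{lem:trace}. To pass from traces to scalars we use Razmyslov's argument with the Capelli polynomial (see \cite[\S1.4]{Row80}). Let $q=n^2$ and
$$\operatorname{Cap}(x;y)=\sum_{\sigma\in S_q}\operatorname{sgn}(\sigma)\,y_0x_{\sigma(1)}y_1\cdots x_{\sigma(q)}y_q.$$
On the $q$-dimensional space $\End\fg$ this is an alternating $q$-linear function of $x$. Left multiplication by $T\in\End\fg$ has trace $n\tr T$ on that space. Therefore
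$$n\tr(T)\operatorname{Cap}(x;y)=\sum_{i=1}^q\operatorname{Cap}(x_1,\ldots,Tx_i,\ldots,x_q;y).$$
Taking $T$, the $x_i$ and the $y_i$ in $S$, we get $\cO(X)\cdot\operatorname{Cap}(x;y)\subset S$.

The values of $\operatorname{Cap}$ on $\End\fg$ span a two-sided ideal. This ideal is nonzero: if the $x_i$ are all the matrix units, one can choose matrix units $y_i$ so that exactly one term survives. So the values span $\End\fg$. Now let the $x_i$ and $y_i$ run through the operators $\Ad b_j$ of \eqref{eq:b}. By multilinearity, the resulting finitely many sections $\operatorname{Cap}(x;y)$ span every fiber of $\End\cL$. They generate the module of all holomorphic endomorphisms over $\cO(X)$, and this module is therefore equal to $S$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Words}
Until Section~\ref{sec:singular}, $X$ is a Stein manifold. Fix $h_1,\ldots,h_m\in\Gamma$, and let $I=\sum_j\ell(h_j)$. Let $\cI$ be the ideal sheaf generated by $I$, and let $X_0$ be its zero set.

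A \emph{word} is a finite product of factors $ah_j^{\pm1}a^{-1}$ in which each $a$ is a nullhomotopic continuous section. The word is \emph{holomorphic} if all the $a$ are holomorphic, and \emph{admissible} if they are holomorphic near $X_0$. Both classes are closed under products and inverses. Note that
$$b[a,h_j]b^{-1}=(ba)h_j(ba)^{-1}\cdot bh_j^{-1}b^{-1}$$
is a word whenever $a$ and $b$ are nullhomotopic.

We write $\log$ for the inverse of $\exp:\cL\to\cG$ near the identity section. For $g\in\Gamma(I)$, the section $\log g$ is defined near $X_0$ and lies in $\cI\cL$.

With the $b_i$ of \eqref{eq:b}, define a fiber preserving holomorphic map
$$W:\cL^{sm}\to\cG,\qquad W(\eta)=\prod_{i,j}b_i\,[\exp\eta_{ij},h_j]\,b_i^{-1},$$
the product being taken in a fixed order. For each continuous section $\eta$, the section $W(\eta)$ is a word. The homotopy $W(t\eta)$ shows that it is nullhomotopic relative to $X_0$. The fiber derivative of $W$ at $0$ is
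$$\Lambda(\eta)=\sum_{i,j}\Ad b_i\,(1-\Ad h_j)\,\eta_{ij}.$$
For a local section $v$ of $\cL$, the sheaf $(\End\cL)v$ is the product of $\cL$ with the ideal generated by the coordinates of $v$. Since the $\Ad b_i$ generate $\End\cL$, it follows that
\begin{equation}\label{eq:image}
\Lambda(\cL^{sm})=\cI\cL\quad\text{as sheaves.}
\end{equation}

\subsection{Factorization over manifolds}
The proof rests on Theorem~\ref{thm:oka} and four propositions.

\begin{proposition}[The first order]\label{prop:first}
For $g\in\Gamma(I)$ there is a holomorphic word $g_1\in\Gamma_0(I)$ such that $\log(gg_1^{-1})$ lies in $\cI^2\cL$ near $X_0$.
\end{proposition}

\begin{proposition}[Near the zero set]\label{prop:near}
Let $g\in\Gamma(I)$ be such that $\log g$ lies in $\cI^2\cL$ near $X_0$. Then $g$ agrees near $X_0$ with an admissible word which is nullhomotopic relative to $X_0$.
\end{proposition}

\begin{proposition}[Away from the zero set]\label{prop:away}
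A continuous section which equals $1$ near $X_0$ and is nullhomotopic relative to $X_0$ is an admissible word.
\end{proposition}

\begin{proposition}[A rich word]\label{prop:rich}
There is a holomorphic word whose factors form a rich tuple at every point of $X\setminus X_0$.
\end{proposition}

Granting these, we prove the following.
\begin{equation}\label{eq:qual}
\text{Every }g\in\Gamma_0(I)\text{ is a holomorphic word.}
\end{equation}
Take $g_1$ from Proposition~\ref{prop:first}. Apply Proposition~\ref{prop:near} to $gg_1^{-1}$ to get a word $g_2$. By Proposition~\ref{prop:away}, $g_3=gg_1^{-1}g_2^{-1}$ is an admissible word. With $g_4$ the word from Proposition~\ref{prop:rich}, the expression
$$g=g_4\,g_4^{-1}\,g_3\,g_2\,g_1$$
satisfies the hypotheses of Theorem~\ref{thm:oka}. The holomorphic conjugating sections which that theorem provides are homotopic to the original ones, so they belong to $\Gamma_0$. This proves \eqref{eq:qual}.

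\subsection{Proofs of Propositions~\ref{prop:first}--\ref{prop:rich}}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
The coherent sheaf $\mathcal M=\cI\cL/\cI^2\cL$ is supported on $X_0$. Let $\delta(g)\in H^0(X,\mathcal M)$ be the class of $\log g$. By the Campbell--Hausdorff formula, $\delta$ is a homomorphism on $\Gamma(I)$. It satisfies $\delta(aga^{-1})=\Ad a\,\delta(g)$.

Near $X_0$ write $\Ad h_j=\exp(\ad\xi_j)$, with $\xi_j$ a holomorphic section of $\cL$ vanishing on $X_0$. The coordinates of the $\xi_j$ generate $\cI$ near $X_0$. The section $h_j$ differs from $\exp\xi_j$ by a central factor. Hence $[b_i,h_j]\in\Gamma_0(I)$ satisfies
$$\delta([b_i,h_j])=(\Ad b_i-1)\xi_j \mod \cI^2\cL.$$
The $\Ad b_i(x)$ have no common nonzero fixed vector. So the bundle map $v\mapsto((\Ad b_i-1)v)_i$ has a left inverse, and the coordinates of the $(\Ad b_i-1)\xi_j$ also generate $\cI$. It follows that the sheaf map
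$$(\End\cL)^{sm}\to\mathcal M,\qquad (T_{ij})\mapsto\sum_{i,j}T_{ij}\,\delta([b_i,h_j])$$
is surjective. Choose global sections $T_{ij}$ that map to $\delta(g)$. By Proposition~\ref{prop:sums}, each $T_{ij}$ is a sum of operators $\pm\Ad a$ with $a\in\Gamma_0$. The product $g_1$ of the corresponding words $a[b_i,h_j]^{\pm1}a^{-1}$ lies in $\Gamma_0(I)$ and has $\delta(g_1)=\delta(g)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:near}]
Let $\Omega$ be a Stein neighbourhood of the zero section in the total space of $\cL^{sm}$ on which $\log W$ is defined. We use the same notation for sheaves on $X$ and their pullbacks to $\Omega$. Let $\mathfrak m$ be the ideal sheaf of the zero section.

The commutator $[\exp\eta,h_j]=\exp(\eta)\exp(-\Ad(h_j)\eta)$ is a holomorphic function of $\eta$ and $\Ad h_j$, and it equals $1$ when $\Ad h_j=1$. Hence $\log W$ is a section of $\cI\cL$. Locally write $\log W=\sum_l f_lw_l$, where the $f_l$ are generators of $\cI$ on $X$. Subtracting from each $w_l$ its Taylor polynomial of degree one in $\eta$, we see that $\log W-\Lambda$ is a section of $\mathfrak m^2\cI\cL$. By \eqref{eq:image} there is a section $Q$ of $\mathfrak m^2\cL^{sm}$ over $\Omega$ such that
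$$\log W(\eta)=\Lambda(\eta+Q(\eta)).$$
The fiber preserving map $\Psi(\eta)=\eta+Q(\eta)$ is tangent to the identity along the zero section. So it has a holomorphic inverse on a neighbourhood of that section.

By \eqref{eq:image} again, $\log g=\Lambda\theta$ on a Stein neighbourhood of $X_0$, where $\theta$ is a section of $\cI\cL^{sm}$. In particular $\theta$ vanishes on $X_0$. Therefore $\eta=\Psi^{-1}(\theta)$ is defined and holomorphic near $X_0$, and $W(\eta)=g$ there. Multiplying $\eta$ by a cutoff function gives a global continuous section $\tilde\eta$, and $W(\tilde\eta)$ is the required word.
\end{proof}

For the next proof we need Vaserstein's factorization \cite{Vas88} for the group $G$. Fix a maximal torus with Lie algebra $\mathfrak t$, and opposite maximal unipotent subgroups $U^\pm$ normalized by it.

\begin{lemma}\label{lem:vaserstein}
Let $Y$ be a locally finite CW-complex of finite dimension. Every nullhomotopic continuous map $Y\to G$ is a finite product of continuous maps into $U^+$ and $U^-$.
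\end{lemma}
\begin{proof}
By the Iwasawa decomposition, the map is the product of a nullhomotopic map into a maximal compact subgroup $K$, a map $\exp\tau$ with $\tau:Y\to\mathfrak t$, and a map into $U^+$.

The group $\pi_1(K)$ is finite. The theorem of Calder and Siegel \cite{CS78} (see also \cite[Section 2]{HW19}) then says that a nullhomotopic map $Y\to K$ has a nullhomotopy which is continuous in the time variable for the uniform distance. So the first factor is a finite product of maps into any prescribed neighbourhood of $1$. By the Gauss decomposition each of these has the form $u^-\exp(\tau)u^+$, with continuous $u^\pm:Y\to U^\pm$ and $\tau:Y\to\mathfrak t$.

Finally, $\exp\tau$ is a product of maps $\alpha^\vee(\lambda)$, where $\alpha$ is a simple root and $\lambda:Y\to\C^*$ is continuous. In $\SL_2$ the matrix $\operatorname{diag}(\lambda,\lambda^{-1})$ is a product of elementary matrices with entries in $\mathbb Z[\lambda^{\pm1}]$.
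\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:away}]
Over $X\setminus X_0$ the bundle map $\Lambda$ is surjective. Choose a smooth right inverse of it and apply the inverse function theorem. We get a neighbourhood $\cN$ of the identity section in $\cG|_{X\setminus X_0}$ on which $W$ has a continuous right inverse sending $1$ to $0$. Call a continuous section $u$ \emph{small} if $u=1$ near $X_0$ and $u$ takes values in $\cN$ over $X\setminus X_0$. A small section equals $W(\eta)$ with $\eta=0$ near $X_0$, so it is an admissible word. It suffices to write the given section $g$ as a finite product of sections $aua^{-1}$, with $u$ small, $a$ nullhomotopic and $a=1$ near $X_0$.

Let $\gamma_t$ be a homotopy relative to $X_0$ with $\gamma_0=1$ and $\gamma_1=g$. On some neighbourhood of $X_0$ we have $g=1$ and $\log\gamma_t$ is defined for all $t$. Replace $\gamma_t$ there by $\exp(\rho\log\gamma_t)$, where $\rho$ vanishes near $X_0$ and equals $1$ near the complement of that neighbourhood. We may thus assume that $\gamma_t=1$ for all $t$ on a neighbourhood $O$ of $X_0$.

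Choose a coloured cover by trivializing sets $O_\nu$, each contained in $O$ or in $X\setminus X_0$, and a subordinate partition of unity. Let $\tau_i$ be the sum of the members of the partition with colour at most $i$, and let $\tau_0=0$. Then $\gamma_t$ is the ordered product over $i$ of the sections
$$x\mapsto\gamma_{t\tau_{i-1}(x)}(x)^{-1}\,\gamma_{t\tau_i(x)}(x).$$
So we may assume that the homotopy is supported in a union of compact subsets of sets $O_\nu\subset X\setminus X_0$ of a single colour.

In each such $O_\nu$ choose a smoothly bounded compact domain $K_\nu$ with the support in its interior. Let $Y_\nu=K_\nu/\partial K_\nu$, with base point $\infty$. In the trivializations, $g$ is a nullhomotopic map from $Y=\bigsqcup_\nu Y_\nu$ to $G$ with value $1$ at each base point. By Lemma~\ref{lem:vaserstein} we have $g=u_1\cdots u_N$ on $Y$, where each $u_k$ maps into $U^+$ or $U^-$. The number $N$ is the same for all $\nu$. On $Y_\nu$ put $v_k=u_ku_k(\infty)^{-1}$ and $p_k=u_1(\infty)\cdots u_k(\infty)$. Since $p_N=1$,
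$$g=\prod_{k=1}^Np_{k-1}v_kp_{k-1}^{-1}.$$
Each $v_k$ extends by $1$ from $K_\nu$ to $O_\nu$, and its image is a compact subset of $U^+$ or $U^-$. Conjugation by a suitable element $t_k$ of the torus moves this image as close to $1$ as we like. So we can make $t_kv_kt_k^{-1}$ take values in $\cN$.

As $G$ is connected, the constant $p_{k-1}t_k^{-1}$ extends from $K_\nu$ to a section $a_k$ which has a nullhomotopy with compact support in $O_\nu$. Then $g=\prod_ka_k(t_kv_kt_k^{-1})a_k^{-1}$ on $O_\nu$. For each $k$ combine the sections obtained for the different $\nu$. By local finiteness, the resulting sections equal $1$ near $X_0$. This is the required factorization.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rich}]
Let $k_1,\ldots,k_M$ be the list $h_1,\ldots,h_m$ repeated $n^2$ times, and let $x\notin X_0$. We claim that there are conjugates $c_i$ of $k_i(x)$ for which the interval $\{1,\ldots,M\}$ is spanning.

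Let $E_i$ be the span of the $\Ad c_J$ with $J\subset\{1,\ldots,i\}$. Then $E_0=\C\cdot1$ and $E_i=E_{i-1}+E_{i-1}\Ad c_i$. Suppose that $k_i(x)$ is not central and that $E_i=E_{i-1}$ for every choice of $c_i$. Then $E_{i-1}$ is stable under right multiplication by the normal subgroup of $\Ad\cG_x$ generated by $\Ad k_i(x)$. That subgroup is all of $\Ad\cG_x$, so $E_{i-1}=\End\cL_x$. At least $n^2$ of the $k_i(x)$ are noncentral, and the claim follows.

Apply Lemma~\ref{lem:generic} on $X\setminus X_0$ to $M$-tuples of the sections \eqref{eq:family}. We obtain finitely many holomorphic words such that, at each point of $X\setminus X_0$, the factors of one of them form a spanning interval. Concatenate these words, and repeat the result three times.
\end{proof}

\subsection{Singular spaces and the proof of Theorem~\ref{thm:conj}}\label{sec:singular}
From now on $X$ is again a Stein space.

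\begin{lemma}\label{lem:level}
For $f\in\cO(X)$, the sections $\exp(f\eta_i)$ and $\exp(\sqrt2f\eta_i)$, $1\leq i\leq r$, belong to $\Gamma_0((f))$, and their levels generate the ideal $(f)$.
\end{lemma}
\begin{proof}
The first assertion is clear, and the second can be checked on germs. Near a zero of $f$, the operator $\exp(f\ad\eta_i)-1$ is $f\ad\eta_i$ times an invertible operator, and some $\ad\eta_i$ is nonzero there. At the other points, note that $\exp(\ad\xi)=\exp(\sqrt2\ad\xi)=1$ forces $\ad\xi$ to be semisimple with all eigenvalues zero, so that $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
We first prove \eqref{eq:qual} for a Stein space $X$, by extending the data to a manifold.

Write $\cL\oplus\cL'=X\times\C^p$. The structure group $\Aut G\subset\GL_n(\C)$ is reductive, so
$$M=\GL_p(\C)/(\Aut G\times\GL_{p-n}(\C))$$
is a smooth affine variety. The decomposition defines a holomorphic map $X\to M$ along which $\cG$ is the pullback of the associated bundle $\cG_M\to M$. Thus $(h_1,\ldots,h_m,g)$ is a holomorphic map $\Theta$ from $X$ to the fiber power $\cG_M^{m+1}$. This is a smooth affine variety, and we embed it in some $\C^q$.

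Extended by zero on $\cL'$, the operators $\Ad h_j-1$ and $\Ad g-1$ become $p\times p$ matrices. Denote their entries by $f_\beta$ and $g_\alpha$ respectively. They are pullbacks of functions on $\cG_M^{m+1}$, and they generate $I$ and $\ell(g)$. Write $g_\alpha=\sum_\beta u_{\alpha\beta}f_\beta$ with $u_{\alpha\beta}\in\cO(X)$. By Narasimhan's theorem \cite{Nar60} there is a proper injective holomorphic map $\iota_0$ from $X$ to a Euclidean space. The map $\iota=(\iota_0,\Theta,(u_{\alpha\beta}))$ is a homeomorphism onto a closed subvariety $\iota(X)$ of a larger Euclidean space.

The manifold $\cG_M^{m+1}$ is a holomorphic retract of a neighbourhood in $\C^q$. So on a neighbourhood $\tilde X$ of $\iota(X)$ we get a bundle $\tilde\cG$, sections $\tilde h_j,\tilde g$ and functions $\tilde f_\beta,\tilde g_\alpha,\tilde u_{\alpha\beta}$, all holomorphic, which pull back under $\iota$ to the given data. Continuous sections of $\tilde\cG$ extend from closed sets to neighbourhoods. Apply this to the closed set $(\iota(X)\times[0,1])\cup(\tilde X\times\{0,1\})$. After shrinking $\tilde X$, the relative nullhomotopy of $g$ extends to a nullhomotopy of $\tilde g$. We may take $\tilde X$ to be Stein.

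Consider the functions $\tilde g_\alpha-\sum_\beta\tilde u_{\alpha\beta}\tilde f_\beta$, together with finitely many functions whose common zero set is $\iota(X)$. All of them vanish on $\iota(X)$. For each of them, add to the list $\tilde h_1,\ldots,\tilde h_m$ the sections given by Lemma~\ref{lem:level}. The level ideal $\tilde I$ of the enlarged list contains $\ell(\tilde g)$, and its zero set is $\iota(X_0)$. Hence $\tilde g\in\Gamma_0(\tilde I)$. By \eqref{eq:qual} on the manifold $\tilde X$, the section $\tilde g$ is a holomorphic word in the enlarged list. The added sections pull back to $1$, so $g$ is a holomorphic word in $h_1,\ldots,h_m$.

It remains to bound the number of factors. If there were no bound for some $G$, $d$ and $m$, there would be examples $(X_\nu,\cG_\nu,h_{1,\nu},\ldots,h_{m,\nu},g_\nu)$, $\nu\in\mathbb N$, in which more than $\nu$ factors are needed. Their disjoint union is an example over a Stein space of dimension at most $d$. It satisfies $g\in\Gamma_0(I)$, since the inclusion $\ell(g)\subset I$ can be checked on germs. By \eqref{eq:qual} this $g$ is a holomorphic word. Restricting the word to $X_\nu$ for large $\nu$ gives a contradiction.
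\end{proof}

\subsection{Proofs of Theorem~\ref{thm:normal} and Theorem~\ref{thm:kernel}}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
Suppose that $H$ is normalized by $\Gamma_0$, and let $I=\sum_{h\in H}\ell(h)$. Then $H\subset C(I)$. Any $g\in\Gamma_0(I)$ lies in $\Gamma_0(\ell(h_1)+\cdots+\ell(h_m))$ for some $h_1,\ldots,h_m\in H$. So $g\in H$ by Theorem~\ref{thm:conj}.

Conversely, suppose that $\Gamma_0(I)\subset H\subset C(I)$. Let $h\in H$ and $a\in\Gamma_0$, and let $a_t$ be a nullhomotopy of $a$. We have $\ell([a,h])\subset\ell(h)$, and the homotopy $[a_t,h]$ equals $1$ wherever $h$ is central. So $[a,h]\in\Gamma_0(\ell(h))\subset H$, and $aha^{-1}=[a,h]h\in H$.

Finally, by Lemma~\ref{lem:level} the levels of the elements of $\Gamma_0(I)$ generate $I$. The two inclusions therefore force $I=\sum_{h\in H}\ell(h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
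The last assertion, and the injectivity of the map from $\Gamma(I)/\Gamma_0(I)$ to homotopy classes, are immediate from the definitions.

For surjectivity, let $\gamma$ be a continuous section equal to $1$ on $X_0$. Cutting off $\log\gamma$, we may assume that $\gamma=1$ on an open neighbourhood $O$ of $X_0$. Let $I=(f_1,\ldots,f_p)$. The graph $\{y=f(x)\}\subset X\times\C^p$ has a Stein neighbourhood $\Omega$ which is disjoint from the closed set $(X\setminus O)\times\{0\}$. The pullback of $\gamma$ to $\Omega$ equals $1$ on $\Omega\cap\{y=0\}$. By the Oka--Grauert principle with interpolation \cite[Theorem 5.4.4]{For17}, it is homotopic relative to this subvariety to a holomorphic section. The level of that section is contained in $(y_1,\ldots,y_p)$. Its restriction to the graph is an element of $\Gamma(I)$ in the class of $\gamma$.
\end{proof}

\subsection{Proofs of the corollaries}

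\begin{proof}[Proof of Corollary~\ref{cor:csp}]
Let $X_0$ be the zero set of a finitely generated ideal $I$. The manifold $X$ has the homotopy type of a complex of dimension at most two. The set $X_0$ is either all of $X$ or has the homotopy type of a complex of dimension at most one. So $H^j(X,X_0)$ vanishes for $j\geq3$, with any local coefficients. Since $G$ is $2$-connected, obstruction theory gives $\Gamma(I)=\Gamma_0(I)$. The same then holds for all ideals, and Theorem~\ref{thm:normal} applies.

In the example $X_0\simeq S^2$, so $\C^3/X_0\simeq S^3$. Theorem~\ref{thm:kernel} gives the quotient $\pi_3(G)\cong\mathbb Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bms}]
For the trivial bundle with fiber $\SL_k(\C)$ we have $\Gamma(I)=\SL_k(R,I)$, and $\Gamma_0=E_k(R)$ by \cite{IK12}. Thus $E_k(R,I)$ is a subgroup of $\Gamma_0(I)$ normalized by $\Gamma_0$. Since $\ell(e_{12}(f))=(f)$, the levels of its elements generate $I$. By Theorem~\ref{thm:normal} it equals $\Gamma_0(I)$, and Theorem~\ref{thm:kernel} finishes the proof.
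\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unip}]
A unipotent holomorphic section $u$ is the exponential of a nilpotent holomorphic section $\xi$, which vanishes wherever $u$ is central. The homotopy $\exp(t\xi)$ shows that $u\in\Gamma_0(\ell(u))$. So the normal subgroup generated by the unipotent sections is contained in $\Gamma_0(I_u)$, and the sum of the levels of its elements is $I_u$. Theorem~\ref{thm:normal} gives (1).

For (2), let $v$ be a section of the vector bundle $V$ and let $\lambda,\mu$ be sections of $V^*$. The automorphism
$$E=1+v\otimes\big(\lambda(v)\mu-\mu(v)\lambda\big)$$
satisfies $(E-1)^2=0$ and $\operatorname{rank}(E-1)\leq1$, and so do its inverse and its conjugates. Let $v,\lambda,\mu$ be linear combinations of finitely many spanning sections. Since $k\geq2$, Lemma~\ref{lem:generic} gives $\dim X+1$ such automorphisms which are nowhere all central. Their levels generate $\cO(X)$, and Theorem~\ref{thm:conj} applies.
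\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:words}]
The group $\Ad G$ contains a nonabelian free group, so $w$ takes a noncentral value on $G$. Substitute sections of the form \eqref{eq:family} into $w$. By Lemma~\ref{lem:generic} we get $d+1$ values of $w$ on $\Gamma_0$ whose levels generate $\cO(X)$. Their conjugates under $\Gamma_0$ are again values of $w$, so Theorem~\ref{thm:conj} gives the first assertion. The same argument with the family $\exp(\sum_it_i\eta_i)$ gives the second.

Taking $w=[x,y]$ shows that $\Gamma_0$ is uniformly perfect. A normal subgroup of finite index $j$ contains all $j$-th powers, and so it is all of $\Gamma_0$. Hence $\Gamma_0$ has no proper subgroup of finite index.
\end{proof}

\end{document}
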